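\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\an}{{\mathrm{an}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\inv}{inv}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{\bf Cubic hypersurfaces and zero cycles of degree one\\ over $p$-adic function fields}
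\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Cassels--Swinnerton-Dyer conjecture predicts that a cubic hypersurface with a $0$-cycle of degree $1$ has a rational point. We prove it, in every dimension and with arbitrary singularities, over function fields of $p$-adic curves and global function fields of characteristic $p$ for $p\geq5$, and over $\C((x,y))$ and related fields. The main geometric ingredient holds over any field of characteristic $0$: a $0$-cycle of degree $1$ singles out an $R$-equivalence class over each extension in which the cubic has a smooth point, compatibly with further extension.
\end{abstract}

\tableofcontents

\section{Introduction}
Let $X$ be the hypersurface defined by a cubic form $f$ over a field $K$. A line cuts out a $0$-cycle of degree $3$, so $X$ has a $0$-cycle of degree $1$ exactly when $f$ has a non-trivial zero over an extension of degree prime to $3$. We say that $K$ \emph{satisfies} (CS) if every cubic hypersurface over $K$ with a $0$-cycle of degree $1$ has a $K$-point. There is no restriction on the dimension or on the singularities. The Cassels--Swinnerton-Dyer conjecture, as formulated by Coray \cite{Cor}, is that every field satisfies (CS). It is the cubic analog of Springer's theorem on quadratic forms.

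Asok and Haesemeyer \cite{AH} give the hypothesis a homotopical meaning. For smooth proper varieties over infinite perfect fields of characteristic $\neq2$, a $0$-cycle of degree $1$ exists if and only if there is a rational point up to stable $\aone$-homotopy. They propose looking for obstructions to lifting such a cycle to a rational point. For cubics, the conjecture predicts that there are none.

\begin{question*}
Over which fields does stable $\aone$-homotopy theory detect rational points on cubic hypersurfaces of every dimension?
\end{question*}

The conjecture holds over $C_1$ fields, and Coray showed that it passes from the residue field to a complete discretely valued field. Our main result treats function fields of curves and some two-dimensional local fields.

\begin{thmintro}[See Theorems \ref{thm:global} and \ref{thm:goingup}]\label{intro:main}
The following fields satisfy \textup{(CS)}.
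\begin{itemize}
\item[A)] Global function fields of characteristic $p\geq5$.
\item[B)] Function fields of curves over $p$-adic fields, and the fraction field of $\Z_p[[x]]$, for $p\geq5$.
\item[C)] Function fields of curves over $\Q_p^{nr}$, for any $p$, or over $\C((t_1))\cdots((t_m))$, and the field $\C((x,y))$.
\end{itemize}
\end{thmintro}

Thus, over the fields in B) and C), a smooth cubic with a rational point up to stable $\aone$-homotopy has a rational point. We do not prove the conjecture over all fields. In particular, the cases of $\Q$ and $\C(x,y)$ remain open.

The proof has three steps. The first is geometric. We construct rational curves of degree $d$ tangent to $X$ along a given $0$-cycle of degree $d$, and use their residual intersections to subtract a rational point from the cycle. A degeneration of these curves gives a cancellation law, and the following result. For smooth proper varieties, $R$-equivalence classes are the $\aone$-connected components of field-valued points \cite{AM}.

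\begin{thmintro}[See Theorem \ref{thm:canonical}]\label{intro:canonical}
Let $X$ be a normal cubic hypersurface of dimension $\geq2$ over a field $K$ of characteristic $0$, with a $0$-cycle of degree $1$ on its smooth locus. For the extensions $E/K$ over which $X$ has a smooth point, there are $R$-equivalence classes $\kappa_E$ of $E$-points on a resolution of $X$, functorial in $E$.
\end{thmintro}

The second step concerns global function fields. The same curves show that the $3$-primary Brauer invariants of a local $0$-cycle of degree $1$ are those of a local point. The fibration method then produces a surface section with no Brauer--Manin obstruction to $0$-cycles of degree $1$. Theorems of Tian and of Alexeev--Schreieder apply to this surface.

The third step is patching on a Berkovich curve. Local points can be glued once their $R$-equivalence classes agree on overlaps, and Theorem \ref{intro:canonical} lets us arrange this. We obtain a local-global principle with no hypothesis on the residue field.

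\begin{thmintro}[See Theorem \ref{thm:lgp}]\label{intro:lgp}
Let $K$ be the function field of a curve over a complete discretely valued field of characteristic $0$. A cubic hypersurface over $K$ has a rational point if and only if it has a $0$-cycle of degree $1$ and a point over every rank one completion of $K$.
\end{thmintro}

\subsubsection*{Relationship with other work}
For cubic surfaces, the conjecture was proved over all fields by Alexeev and Schreieder \cite{AS}, building on \cite{Cor,Voi}. Residuation by rational curves goes back to Springer and Cassels; see also \cite{Cor,Ma}. Tangency along a point of degree $4$ is used in \cite{AS}.

For smooth cubics of dimension $\geq4$ and $p\geq7$, Theorem \ref{intro:main}A follows from Tian's Hasse principle \cite{Ti17}. An application by Colliot-Th\'el\`ene and Wittenberg to the Hasse principle for cubic hypersurfaces is mentioned in \cite{AS}, and we claim no novelty for the smooth case of A). The singular case is needed even for smooth cubics in B), since their reductions can be singular. Section \ref{s:global} follows Harari's method \cite{Har}. Its local lemma is a higher-dimensional relative of the work of Rivera and Viray on cubic surfaces \cite{RV}.

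The successive approximation in Section \ref{s:patching} is modeled on the factorization theorems for groups in \cite{HHK,Kra}, in the analytic setting of Mehmeti \cite{Meh}. For tori, $R$-equivalence appears as a patching obstruction in \cite{CTHHKPS}.

\section{Preliminaries and reductions}
Section \ref{ss:R} recalls what we need about $R$-equivalence. Section \ref{ss:shape} restricts the geometry of a possible counterexample, and Section \ref{ss:hensel} extends Coray's theorem to non-discrete valuations.

Throughout, $V$ has dimension $n+1$, and $X\subset\PP(V)$ is defined by the cubic form $f$. We write $X^\circ$ for the smooth locus, and regard points of $\PP(V)$ as lines in $V$. The third intersection point of $X$ with the line through $y$ and $y'$ is written $y\circ y'$.

\subsection{$R$-equivalence}\label{ss:R}
In this subsection, fields have characteristic $0$. For a smooth quasi-projective $K$-variety $Y$ and an extension $E/K$, put
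\[
\langle Y\rangle(E):=\overline Y(E)/R,
\]
where $\overline Y$ is a smooth projective compactification. By resolution of singularities and \cite[Proposition 10]{CTS}, this is independent of $\overline Y$ and functorial in $Y$.

The construction commutes with finite products and with filtered unions of fields. It sends dense open immersions to bijections, and affine spaces to a point. Hence rational maps act on it. A dominant morphism inducing a purely transcendental extension of function fields acts bijectively.

\begin{thm}[Koll\'ar \cite{Kol99}, {\cite[Theorem 23]{Kol04}}]\label{thm:kollar}
Let $Y$ be smooth, projective and rationally connected over a large field $E$, for instance a field that is henselian for a non-trivial valuation. Every $R$-equivalence class in $Y(E)$ is Zariski dense. Any two points of a class are images of $E$-points under a single morphism $\PP^1_E\to Y$.
\end{thm}

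\subsection{The shape of a counterexample}\label{ss:shape}
An anisotropic cubic form stays anisotropic over a quadratic extension, by the chord construction. We also use the following theorem.

\begin{thm}[{\cite[Theorem 1.2]{AS}}]\label{thm:AS}
Over any field, an anisotropic cubic form in at most four variables stays anisotropic over every finite extension of degree prime to $3$.
\end{thm}

The reference treats exactly four variables. To add a variable, replace $f$ by $f+tw^3$ over $K((t))$.

\begin{lem}\label{lem:shape}
Let $K$ be infinite of characteristic $\neq2,3$. Suppose $X$ has a $0$-cycle of degree $1$ but no $K$-point. Then:
\begin{itemize}
\item[i)] $n\geq4$, and $X$ is geometrically integral and is not a cone;
\item[ii)] $X^\circ(E)\neq\emptyset$ for every extension $E$ with $X(E)\neq\emptyset$;
\item[iii)] $X^\circ$ has a $0$-cycle of degree $1$ supported on separable points;
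\item[iv)] the section of $X$ by a general $\PP^3$ is smooth.
\end{itemize}
\end{lem}

\begin{proof}
Theorem \ref{thm:AS} gives $n\geq4$. The vertex of $X$ is the $K$-linear space $\{v:\partial_vf=0\}$. It lies in $X$, so it is empty.

If $f$ is geometrically reducible, it has a linear factor. The restriction of $f$ to a $K$-line is irreducible, so $f$ is then a product of three transitively permuted linear forms. They are still permuted transitively over an extension of degree prime to $3$. A zero over such an extension kills all three and lies in the vertex, a contradiction. This proves i).

A singular $E$-point has multiplicity $2$, so projection from it makes $X_E$ rational. This gives ii), and a $0$-cycle of degree $1$ on $X^\circ$. Its support can be taken separable by \cite[Theorem 9.2]{GLL}.

By Theorem \ref{thm:AS}, every closed point on a surface section of $X$ has degree divisible by $3$, hence separable degree divisible by $3$. An integral plane cubic has at most one singular point, so the general plane section is smooth. The general surface section $S$ is then normal and has at most four singular points. If it is singular, it has exactly three, and they are conjugate.

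In that case, let $\Sigma$ be the reduced one-dimensional part of the singular locus of a general threefold section $X_1$. The singular scheme of $S$ is finite and cut out by quadrics, so $\deg\Sigma\leq8$. The geometric multiplicity of $\Sigma$ is therefore at most $2$. It is a power of the characteristic exponent, so it equals $1$. Thus $\Sigma$ is geometrically an integral curve of degree $3$ or a union of three conjugate lines.

All chords of $\Sigma$ lie in $X_1$. The chords of a twisted cubic, or of two skew lines, fill a $\PP^3$, which cannot lie in the integral threefold $X_1$. So either $\Sigma$ spans a $K$-plane contained in $X$, or it consists of three lines through a $K$-point. Both are impossible.
\end{proof}

\subsection{Henselian fields}\label{ss:hensel}

\begin{prop}\label{prop:hensel}
Let $E$ be henselian for a valuation of rank one. If its residue field $\tilde E$ satisfies \textup{(CS)}, so does $E$.
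\end{prop}

\begin{proof}
Let $f$ be anisotropic over $E$, and let $L/E$ have degree prime to $3$. We show that $f_L$ is anisotropic. If the valuation is discrete, adjoin successive square roots of a uniformizer. This preserves anisotropy, the residue field, and any $0$-cycle of degree $1$. So we may assume that $|E^\times|$ is dense.

Put $\|x\|=|f(x)|^{1/3}$. For independent $x,y\in V$, the polynomial $f(y+Tx)$ is irreducible, so its roots have equal absolute values. Its coefficient of $T^j$ is therefore bounded by $\|x\|^j\|y\|^{3-j}$. In particular, $\|\cdot\|$ is an ultrametric norm.

Write $f(x;y)$ for the coefficient of $T$. The coefficient of $\alpha\beta\gamma$ in $f(\alpha x+\beta y+\gamma z)$ is
\[
f(x;y+z)-f(x;y)-f(x;z).
\]
Rescaling $z$ so that $\|z\|$ approaches $\|y\|$, we bound this by $\|x\|\|y\|\|z\|$. Hence, for any vectors $e_i$,
\begin{equation}\label{eq:bound}
\bigl|\text{coefficient of }T_iT_jT_k\text{ in }f\bigl(\textstyle\sum T_le_l\bigr)\bigr|\leq\|e_i\|\|e_j\|\|e_k\|.
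\end{equation}

If the residue characteristic is not $3$, then $V$ has an orthogonal basis. Indeed, $x\mapsto y\,f(x;y)/3f(y)$ is a projection of norm $1$ onto $Ey$, and we conclude by induction. If the residue characteristic is $3$, then $L/E$ has no defect by Ostrowski's lemma, so $L$ has an orthogonal $E$-basis. In both cases a non-zero $x\in V_L$ can be written $\sum\lambda_ie_i$, with non-zero $\lambda_i\in L$ and $e_i\in V$, where one of the two families is orthogonal.

Let $I$ be the set of indices for which $|\lambda_i|\|e_i\|$ is maximal. For $i,j\in I$, the ratio $\|e_i\|/\|e_j\|$ lies in $|L^\times|$, and its cube lies in $|E^\times|$. The ramification index is prime to $3$, so the ratio lies in $|E^\times|$. After rescaling the $e_i$, the form $f$ and the vector $x$, we may assume $\|e_i\|=|\lambda_i|=1$ for $i\in I$.

By \eqref{eq:bound}, $f$ reduces to a cubic form $\tilde f$ on $\tilde V=\{\|v\|\leq1\}/\{\|v\|<1\}$. This form is anisotropic by the definition of the norm. Moreover $f(x)$ reduces to
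\[
\tilde f\Bigl(\sum_{i\in I}\tilde\lambda_i\tilde e_i\Bigr).
\]
The vector here is non-zero in $\tilde V\otimes\tilde L$, because one of the two reduced families is linearly independent over $\tilde E$. Since $[\tilde L:\tilde E]$ is prime to $3$, the hypothesis gives $f(x)\neq0$.
\end{proof}

\section{Tangent curves and the canonical class}
In this section, $K$ is infinite of characteristic $\neq2,3$, and $X$ is a geometrically normal cubic of dimension $\geq2$. Its general plane section is thus smooth. Section \ref{ss:tangent} constructs the tangent curves and their degeneration. Section \ref{ss:canonical} proves Theorem \ref{intro:canonical}.

\subsection{Rational curves tangent along a $0$-cycle}\label{ss:tangent}
Let $T$ be the variety of pairs $(y,\ell)$, where $y\in X^\circ$ and $\ell$ is a line with $\ell\cdot X=2y+y'$ and $y'\neq y$. It is a dense open subset of the projectivized tangent bundle of $X^\circ$. The point $y'$ lies in $X^\circ$, since the intersection there is transversal.

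\begin{defn}
The variety $\Conf_d$ is the quotient by the symmetric group of
\[
\{(p_i,t_i)_{i}\in(X^\circ\times\PP^1)^d:\ t_1,\dots,t_d\text{ are distinct}\}.
\]
We call the $t_i$ \emph{labels}.
\end{defn}

This variety is smooth and geometrically integral. A separable closed point of degree $d$ on $X^\circ$, together with a primitive element of its residue field, gives a $K$-point of $\Conf_d$.

Let $P=\{(p_i,t_i)\}$ have finite labels, and let $v\in V$. Consider the $V$-valued functions
\[
x(s)=v+\sum_{i=1}^d\frac{z_i}{s-t_i},\qquad z_i\in p_i.
\]
The poles of $f(x(s))$ are at most simple if and only if
\begin{equation}\label{eq:tangent}
\nabla f(p_i)\cdot\Bigl(v+\sum_{j\neq i}\frac{z_j}{t_i-t_j}\Bigr)=0\qquad(1\leq i\leq d).
\end{equation}
Choose generators of the lines $p_i$, and put $b_{ij}=\nabla f(p_i)\cdot p_j$. Then \eqref{eq:tangent} is a linear system in the $z_j$. Its matrix $\Theta$ has zero diagonal and entries $b_{ij}/(t_i-t_j)$.

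\begin{lem}\label{lem:theta}
For $d\geq2$, the open subset $\Conf'_d$ where the labels are finite and $\det\Theta\neq0$ is non-empty.
\end{lem}

\begin{proof}
On a transversal line, choose $p_1,p_2$ and $p_3=p_1+p_2$ so that $f(\alpha p_1+\beta p_2)=c\alpha\beta(\alpha-\beta)$ with $c\neq0$. Then
\[
b_{12}=b_{13}=b_{31}=c,\qquad b_{21}=b_{23}=b_{32}=-c.
\]
For $p_1,p_2$ the determinant is $-c^2/(t_1-t_2)^2$. For $p_1,p_2,p_3$ it is
\[
\frac{-2c^3}{(t_1-t_2)(t_2-t_3)(t_3-t_1)}.
\]
In general, partition the indices into pairs and triples. On a block $J$, use the points above and labels $t_i=a_J+\epsilon u_i$, with the $a_J$ distinct and the $u_i$ distinct. At $\epsilon=0$, the matrix $\epsilon\Theta$ specializes to an invertible block diagonal matrix.
\end{proof}

For $(P,v)\in\Conf'_d\times V$, let $x_{P,v}$ be the unique solution of \eqref{eq:tangent}. Let $W_d\subset\Conf'_d\times V$ be the open subset where $f(x_{P,v})$ has a pole at every $t_i$ and has $d$ distinct zeros $s_1,\dots,s_d\in\PP^1$. There $x_{P,v}$ is a rational curve of degree $d$. It meets $X$ doubly at the $p_i$ and transversally at the $x_{P,v}(s_j)$, which therefore lie in $X^\circ$. We obtain the \emph{residual map}
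\[
r:W_d\longrightarrow\Conf_d,\qquad(P,v)\longmapsto\{(x_{P,v}(s_j),s_j)\}.
\]

Let $W_d^\flat\subset W_d$ be the locus $f(v)=0$. It is open in the product of $\Conf_d$ with the punctured cone over $X^\circ$. On it, one of the $s_j$ is $\infty$, so
\begin{equation}\label{eq:split}
r(P,v)=r^\flat(P,v)\sqcup\{([v],\infty)\}
\end{equation}
for a morphism $r^\flat:W_d^\flat\to\Conf_{d-1}$.

\subsubsection*{Breaking off a tangent line}
Assume $d\geq2$ and $W_d\neq\emptyset$. Let $B$ be the variety of triples $(P,y,\epsilon)\in\Conf'_d\times X^\circ\times\aone$ with $\epsilon t_i\neq1$ for all $i$. For $v\in V$ and $z\in y$, consider
\[
x(s)=v+\sum_{i=1}^d\frac{z_i}{s-t_i}+\frac{z}{\epsilon s-1}.
\]
As $\Theta$ is invertible, there are unique $z_i\in p_i$ for which $f(x(s))$ has at most simple poles at the $t_i$. With this choice, let $Z$ be the scheme of tuples $(P,y,\epsilon,v,z)$ satisfying
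\begin{equation}\label{eq:Z}
f(v)=0,\qquad\nabla f(y)\cdot\Bigl(v+\epsilon\sum_i\frac{z_i}{1-\epsilon t_i}\Bigr)=0.
\end{equation}
For $\epsilon\neq0$, the second equation says that the pole of $f(x(s))$ at $1/\epsilon$ is at most simple. For $\epsilon=0$, we have $x=x_{P,v-z}$. In both cases
\[
q(s)=f(x(s))\,(\epsilon s-1)\prod_i(s-t_i)
\]
is a polynomial of degree at most $d$.

Let $Z^\circ\subset Z$ be the open subset where $Z\to B$ is smooth, $[v]\in X^\circ$, and $q$ has $d$ simple roots, none equal to a $t_i$ or to $1/\epsilon$. Evaluating $x$ at these roots gives a morphism $r_Z:Z^\circ\to\Conf_d$. We use two subvarieties of $Z^\circ$.

\begin{itemize}
\item[(I)] Let $Z^*\subset Z^\circ$ be the open subset where $\epsilon\neq0$ and $P^+=P\sqcup\{(y,1/\epsilon)\}$ lies in $\Conf'_{d+1}$. It is dense, by Lemma \ref{lem:theta} and the smoothness of $Z^\circ\to B$. On $Z^*$ we have $(P^+,v)\in W^\flat_{d+1}$ and $r_Z=r^\flat(P^+,v)$.

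\item[(II)] Let $Z_0$ be the variety of tuples with $\epsilon=0$ such that $[v]$ is the residual point of a pair $(y,\ell)\in T$, and $(P,v-z)\in W_d$. The lines $\ell$ sweep out a dense subset of $\PP(V)$, as one sees on plane sections. So $Z_0$ is a dense open subset of a rank $2$ vector bundle over $\Conf_d\times T$. At its points, the $v$-differentials of the equations \eqref{eq:Z} are $\nabla f(v)$ and $\nabla f(y)$. These are independent, since only the second vanishes on $\ell$. Hence $Z_0\subset Z^\circ$. On $Z_0$ we have $r_Z=r(P,v-z)$.
\end{itemize}

\begin{prop}\label{prop:nonempty}
For every $d\geq2$, the varieties $W_d$ and $W_{d+1}^\flat$ are non-empty.
\end{prop}

\begin{proof}
If $W_d\neq\emptyset$, then (II) and (I) show that $W^\flat_{d+1}$, and hence $W_{d+1}$, is non-empty. It remains to treat $W_2$.

Take general points $p_1,p_2$ on a smooth plane section, and consider the pencil of conics tangent to it at both. The union of the two tangent lines has two further intersection points, distinct from each other and from the $p_i$. So does a general member, which is smooth. A parametrization of that conic gives a point of $W_2$.
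\end{proof}

\subsection{The canonical class}\label{ss:canonical}
Now assume that $K$ has characteristic $0$. Fix $E/K$ and put $M_d=\langle\Conf_d\rangle(E)$, so that $M_1=\langle X^\circ\rangle(E)$. We have the following operations, all functorial in $E$.
\begin{itemize}
\item Disjoint union, a dominant rational map, gives a commutative and associative addition $M_d\times M_e\to M_{d+e}$.
\item The morphism $T\to X^\circ$, $(y,\ell)\mapsto y'$, gives $\tau:M_1\to M_1$.
\item For $d\geq2$, the morphism $r$ gives $D:M_d\to M_d$.
\item For $d\geq3$, the morphism $r^\flat$ gives $\rho:M_d\times M_1\to M_{d-1}$.
\end{itemize}
Transversal line sections with distinct finite labels form an open subset of a vector bundle over an open subset of a Grassmannian. This variety is rational, so it defines a single class $h\in M_3$.

\begin{lem}\label{lem:relations}
Let $P,P'\in M_d$ and $y\in M_1$.
\begin{itemize}
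\item[i)] $y+y+\tau y=h$.
\item[ii)] If $d\geq3$, then $DP=\rho(P,y)+y$.
\item[iii)] If $d\geq2$, then $\rho(P+y,\tau y)=DP$.
\item[iv)] If $d\geq2$, then $D(P+y)=DP+\tau y$, and $P+y=P'+y$ implies $DP=DP'$.
\end{itemize}
\end{lem}

\begin{proof}
Consider lines $\ell\not\subset X$ with an ordering $\ell\cdot X=y_1+y_2+y_3$, where $y_i\in X^\circ$. They form an open subset $\Lambda$ of the blow-up of $X^\circ\times X^\circ$ along the diagonal. Fixed labels give a morphism $\Lambda\to\Conf_3$. The induced map $\langle\Lambda\rangle(E)\to M_3$ is constant with value $h$, since this is so on the dense open subset of transversal lines. Restriction to $T\subset\Lambda$ gives i).

Statement ii) follows from \eqref{eq:split}. By (I), the map induced by $r_Z$ on $\langle Z^\circ\rangle=\langle Z^*\rangle$ is $\rho(P+y,[v])$. Restrict this identity to $\langle Z_0\rangle(E)=M_d\times M_1$. There $[v]$ induces $\tau y$, and $r_Z$ induces $DP$ by (II). This proves iii). Statement iv) follows from ii) and iii).
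\end{proof}

\begin{thm}\label{thm:canonical}
Suppose $X^\circ$ has a $0$-cycle of degree $1$. For the extensions $E/K$ with $X^\circ(E)\neq\emptyset$, there are classes $\kappa_E\in\langle X^\circ\rangle(E)$ that are compatible with all $K$-embeddings $E\to E'$.
\end{thm}

\begin{proof}
Take a closed point of degree prime to $3$, and double its class if necessary. This gives $P\in\langle\Conf_{3m+2}\rangle(K)$ for some $m\geq0$. Fix $P$ once and for all.

Given $E$, choose $y\in M_1$. For any $x_1,\dots,x_{3m}\in M_1$, repeated use of parts ii) and iv) of Lemma \ref{lem:relations} gives
\[
D^{3m}P=Q+\sum_{i=1}^{3m}\tau^{3m-i}x_i\qquad\text{for some }Q\in M_2.
\]
Take $x_i=\tau^{i+1}y$ when $3\mid i$, and $x_i=\tau^iy$ otherwise. By part i), we obtain
\begin{equation}\label{eq:Q}
D^{3m}P=Q+mh.
\end{equation}

Suppose $Q'\in M_2$ is another solution of \eqref{eq:Q}. Write $mh$ as a sum of $3m$ elements of $M_1$. Part iv) removes one summand at the cost of applying $D$. After $3m$ steps we get $D^{3m}Q=D^{3m}Q'$.

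So $D^{3m}Q\in M_2$ depends only on $P$ and $E$. It is functorial in $E$, because \eqref{eq:Q} is preserved by field extension. Let $\kappa_E$ be its image under the chord map $\Conf_2\dashrightarrow X^\circ$.
\end{proof}

\section{Brauer invariants and global function fields}\label{s:global}
Section \ref{ss:local} replaces local $0$-cycles by local points. Section \ref{ss:sections} uses this to prove Theorem \ref{intro:main}A. From now on, $h$ denotes the $0$-cycle cut out by a transversal line, and $A\{3\}$ is the $3$-primary part of a torsion group $A$.

\subsection{Local invariants}\label{ss:local}

\begin{lem}\label{lem:local}
Let $E$ be a non-archimedean local field of characteristic $\neq2,3$. Let $X$ be a geometrically normal cubic of dimension $\geq2$ over $E$, with $X^\circ(E)\neq\emptyset$. Let $A\subset\Br(X^\circ)$ be a finite $3$-group, and let
\[
\ev:Z_0(X^\circ)\longrightarrow A^\vee=\operatorname{Hom}(A,\Q/\Z)
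\]
be the evaluation map. Then $\ev(X^\circ(E))$ is a coset of a subgroup. It contains $\ev(z)$ for every $0$-cycle $z$ of degree $1$ supported on separable points.
\end{lem}

\begin{proof}
Let $U\subset V\otimes H^0(\PP^1,\OO(d))$ parametrize the maps $x:\PP^1\to\PP(V)$ of degree $d$ that avoid the singular locus of $X$ and do not lie in $X$. Its complement has codimension at least $2$, because $X$ is normal. By purity, $H^2(U,\mu_{3^e})=H^2(E,\mu_{3^e})$ for all $e$.

The divisors $x^*X$ form a finite flat $U$-scheme mapping to $X^\circ$. The trace to $U$ of a class in $H^2(X^\circ,\mu_{3^e})$ is therefore constant. Comparing with a $d$-fold cover of a line gives
\begin{equation}\label{eq:abel}
\ev(x^*X)=d\ev(h)\qquad\text{for all }x\in U(E).
\end{equation}

Put $I=\ev(X^\circ(E))$. Evaluation is locally constant, so each of its values is taken on a Zariski dense set. By \eqref{eq:abel} for lines, $I$ is stable under $(a,b)\mapsto\ev(h)-a-b$. Fix $a_0\in I$, and put $J=I-a_0$ and $c=\ev(h)-3a_0$. Then $J$ contains $0$ and is stable under $(a,b)\mapsto c-a-b$. It follows that $J$ contains $c$ and is stable under addition. Being finite, it is a subgroup.

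Put $\ev_0(z)=\ev(z)-\deg(z)a_0\in A^\vee/J$. This vanishes on rational points and on $h$. We show by induction on $d$ that it vanishes on the cycle underlying any $P\in\Conf_d(E)$. By local constancy, we may assume $P$ is general. For $d=2$, use the line spanned by $P$. For $d\geq3$, Proposition \ref{prop:nonempty} provides $v$ with $(P,v)\in W_d^\flat(E)$. Then
\[
x_{P,v}^*X=2P+r^\flat(P,v)+[v].
\]
By \eqref{eq:abel} and induction, $2\ev_0(P)=0$, so $\ev_0(P)=0$. Thus $\ev_0$ vanishes on all separable closed points, which proves the last assertion.
\end{proof}

\subsection{Surface sections}\label{ss:sections}
We use the following case of Tian's theorem on $0$-cycles on geometrically rational surfaces.

\begin{thm}[Tian \cite{Ti25}]\label{thm:tian}
Let $S$ be a smooth cubic surface over a global function field of characteristic $\neq3$. If there is a family of local $0$-cycles of degree $1$ orthogonal to $\Br(S)$, then $S$ has a $0$-cycle of degree prime to $3$.
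\end{thm}

\begin{thm}\label{thm:global}
A global function field $K$ of characteristic $p\geq5$ satisfies \textup{(CS)}.
\end{thm}

\begin{proof}
Suppose $X$ is a counterexample. Lemma \ref{lem:shape} applies; let $z$ be a separable $0$-cycle of degree $1$ on $X^\circ$. Finite fields satisfy (CS), by the Chevalley--Warning theorem and Theorem \ref{thm:AS}. Proposition \ref{prop:hensel} then gives $X^\circ(K_v)\neq\emptyset$ for every place $v$.

\smallskip\noindent\emph{Step 1: choice of a pencil.}
We use the Lefschetz theorem for general hyperplane sections of a smooth quasi-projective variety of dimension $m$. With constant finite coefficients of order prime to $p$, restriction on geometric cohomology is bijective below degree $m-1$ and injective in degree $m-1$. This follows from generic base change and Artin vanishing; see Deligne's argument in \cite[Appendix]{Kat}.

A general surface section is a smooth cubic surface, so $H^1(X^\circ_{\bar K},\mu_{81})=0$. By the Hochschild--Serre and Kummer sequences, $\Br(X^\circ)[81]$ is generated by constants and a finite subgroup $A$. The same sequences show that, for a general threefold section $X_1$, the map
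\begin{equation}\label{eq:lefschetz}
\Br(X^\circ)[81]\longrightarrow\Br(X_1^\circ)[81]
\end{equation}
is surjective.

Choose a general plane $\Pi$, and let $\Gamma=X\cap\Pi$, a smooth curve. The surface sections $S_t$ containing $\Gamma$ are parametrized by $t\in\PP^{n-3}$. Call a point $x\in X^\circ(K_v)$ \emph{good} if $\inv_v\alpha(x)=\inv_v\alpha(z)$ for all $\alpha\in A$. For $v$ outside a finite set $\Sigma$, the set $\Gamma(K_v)$ is non-empty and consists of good points, since both sides vanish.

For $v\in\Sigma$, the good points form a non-empty open set by Lemma \ref{lem:local}. Projection from $\Pi$ is generically smooth on $X$. So $S_t$ has a good $K_v$-point for all $t$ in a non-empty open set $\Omega_v\subset\PP^{n-3}(K_v)$.

By weak approximation, choose a general $K$-line $\PP^1\subset\PP^{n-3}$ meeting every $\Omega_v$. It corresponds to a threefold section $X_1\supset\Gamma$ for which \eqref{eq:lefschetz} is surjective. Let $Y\to\PP^1$ be the blow-up of $X_1^\circ$ along $\Gamma$. Its generic fiber $S$ is a smooth projective cubic surface. All its fibers are geometrically integral, since each $S_t$ has the smooth hyperplane section $\Gamma$.

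\smallskip\noindent\emph{Step 2: classes with constant residues.}
Put $N=H^1(K(t),\Pic\bar S)\{3\}$. This finite group is killed by $81$, since $|W(E_6)|=81\cdot640$. We have $H^3(K(t),\mathbb G_m)\{3\}=0$, by the residue sequence and Tate's theorem that $H^2(-,\Q/\Z)$ vanishes for global fields. Hence
\[
N=\Br(S)\{3\}\big/\operatorname{im}\Br(K(t))\{3\}.
\]
Let $N_0\subset N$ consist of the classes whose residue along every closed fiber $Y_P$ is constant, that is, comes from $H^1(K(P),\Q_3/\Z_3)$.

We claim that every element of $N_0$ comes from $\Br(X^\circ)[81]$. By Faddeev's exact sequence, it has a representative $\alpha$ that is unramified over $\aone$, with a constant residue $\chi$ over $\infty$. The restriction of $\alpha$ to the exceptional divisor $\Gamma\times\PP^1$ is unramified on $\Gamma\times\aone$. It is therefore pulled back from $\Gamma$, and $\chi=0$. By purity,
\[
\alpha\in\Br(Y)\{3\}=\Br(X_1^\circ)\{3\}.
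\]
The class $81\alpha$ comes from $K(t)$. The fibers being geometrically integral, it comes from $\Br(\PP^1)=\Br(K)$. Since $\Br(K)$ is divisible, we may change $\alpha$ by a constant so that $81\alpha=0$. The claim follows from \eqref{eq:lefschetz}.

\smallskip\noindent\emph{Step 3: the other classes.}
Choose a finite subgroup $A'\subset\Br(S)\{3\}$ surjecting onto $N$. Let $\alpha\in A'$ have image outside $N_0$. Then its residue $\chi$ along some fiber $Y_P$ is geometrically non-trivial.

Spread out the data over an open subset of the curve with function field $K$. By Chebotarev's theorem, for infinitely many places $w$ the closure of $P$ has a regular point rational over the residue field of $w$. Let $\Omega_w\subset\PP^1(K_w)$ be the set of $t$ whose closure meets that of $P$ at this point with multiplicity $1$. It is open and non-empty.

Exclude finitely many $w$, and let $t\in\Omega_w$. Suppose $x\in S_t(K_w)$ has smooth reduction $\bar x$ in the locus where $\chi$ is unramified. Functoriality of residues gives
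\[
\inv_w\alpha(x)=\chi(\operatorname{Frob}_{\bar x});
\]
compare \cite[\S2]{Har}. Every rational point $\bar x$ of this locus lifts, by Hensel's lemma. By the Lang--Weil estimates, the right side takes at least two values when the residue field is large.

So we can choose $w\notin\Sigma$ such that $\alpha$ is non-constant on $S_t(K_w)$ for all $t\in\Omega_w$. Do this for each such $\alpha$, using distinct places.

\smallskip\noindent\emph{Step 4: choice of a surface.}
Hilbert's irreducibility theorem is compatible with weak approximation \cite{FJ}. Choose $t\in K$ in all the sets $\Omega_v$ and $\Omega_w$, such that $S_t$ is smooth and has the same Galois group on its $27$ lines as $S$. We also require the finitely many Brauer classes used above to be defined at $t$. Then $S_t$ has points everywhere locally, and specialization identifies $N$ with $(\Br(S_t)/\Br(K))\{3\}$.

Each adelic point of $S_t$ defines a character of $N$. By Lemma \ref{lem:local}, applied to $S_t$ at each place, these characters form a coset of a subgroup $J\subset N^\vee$. A class annihilated by $J$ is constant on each $S_t(K_v)$, so it lies in $N_0$ by Step 3. Therefore $J\supset N_0^\perp$.

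By Step 1, $S_t$ has an adelic point all of whose components are good. By Step 2 and the reciprocity law for the global cycle $z$, its character lies in $N_0^\perp$. The coset therefore contains $0$. In other words, some adelic point $(x_v)$ is orthogonal to $\Br(S_t)\{3\}$.

The local cycles $640x_v-213h$ have degree $1$. They are orthogonal to all of $\Br(S_t)$, because $|W(E_6)|$ kills $\Br(S_t)/\Br(K)$. Theorems \ref{thm:tian} and \ref{thm:AS} now give a $K$-point on $S_t\subset X$, a contradiction.
\end{proof}

\begin{rem}
The proof also works over a number field, if the conclusion of Theorem \ref{thm:tian} is assumed there. So (CS) for number fields, in all dimensions, follows from the conjecture that the Brauer--Manin obstruction controls $0$-cycles of degree $1$ on smooth cubic surfaces.
\end{rem}

\section{Patching and rational points}\label{s:patching}
We patch unirational parametrizations rather than points. Section \ref{ss:charts} compares parametrizations in the same $R$-equivalence class. Section \ref{ss:patch} glues them, and Section \ref{ss:final} proves the remaining statements of the introduction.

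In Sections \ref{ss:charts} and \ref{ss:patch}, the characteristic is $0$, and $X$ is a geometrically integral cubic of dimension $m\geq2$ that is not a cone.

\subsection{Charts}\label{ss:charts}

\begin{defn}
A \emph{chart} over $E$ is a dominant rational map $\varphi:\mathbb A^N_E\dashrightarrow X^\circ_E$. Its \emph{class} is the image of the one-point set $\langle\mathbb A^N\rangle(E)$. Two charts $\varphi$ and $\psi$ are \emph{adjacent} if $\varphi(a)=\psi(b)$ for some $E$-points $a$ and $b$ at which they are defined and smooth.
\end{defn}

\begin{lem}\label{lem:charts}
Let $E$ be henselian for a non-trivial valuation, with $X^\circ(E)\neq\emptyset$. Every element of $\langle X^\circ\rangle(E)$ is the class of a chart. If two charts have the same class, some chart is adjacent to both.
\end{lem}

\begin{proof}
A cubic as above with a smooth rational point is unirational \cite{Kol02}, so there is a chart $\theta$. Let $x\in X^\circ(E)$. For a general $E$-point $c_0$, the map $\theta$ is smooth at $c_0$, and the line through $x$ and $\theta(c_0)$ is transversal to $X$. Then
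\[
c\longmapsto\theta(c)\circ(\theta(c_0)\circ x)
\]
is smooth at $c_0$, with value $x$. Every class contains such a point $x$ by Theorem \ref{thm:kollar}. This proves the first assertion.

Let $x$ and $y$ be values of the two given charts at $E$-points where they are smooth. By Theorem \ref{thm:kollar}, there is a rational map $\gamma:\aone_E\dashrightarrow X^\circ$ with $\gamma(0)=x$ and $\gamma(1)=y$. For general $c_0$, the chart
\[
(s,c)\longmapsto\theta(c)\circ(\theta(c_0)\circ\gamma(s))
\]
is smooth at $(0,c_0)$ and $(1,c_0)$, with values $x$ and $y$.
\end{proof}

\subsection{Patching charts}\label{ss:patch}

\subsubsection*{Recollection: Berkovich curves}
Let $F$ be a complete discretely valued field of characteristic $0$, with residue field $k$. Let $C$ be a smooth projective geometrically connected $F$-curve, and put $K=F(C)$. Write $\M$ for the sheaf of meromorphic functions on $C^\an$. We use the following facts from \cite{Ber90}, \cite[\S2]{Ber93} and \cite[\S\S1--2]{Meh}.

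\begin{itemize}
\item[(B1)] We have $\M(C^\an)=K$. If $\xi$ is a rigid point, then $\M_\xi$ is a henselian discretely valued field whose residue field is finite over $F$. Otherwise, $\M_\xi$ is henselian of rank one with completion $\HH(\xi)$, and its residue field has transcendence degree at most $1$ over $k$.

\item[(B2)] Every open cover is refined by a \emph{nice cover}. This is a finite cover by connected affinoid domains $U_i$ whose pairwise intersections form a finite set $S$ of points of type $3$. Such a point has only two branches, so we may assume that each $\eta\in S$ lies in exactly two members. The set $\{\eta\}$ is affinoid with algebra $\HH(\eta)$.
\end{itemize}

Given a nice cover, take an effective divisor $G$ with $H^1(C,\OO(G))=0$. By Tate acyclicity and GAGA, the \v Cech differential
\[
\delta:\bigoplus_i\OO(G)(U_i)^m\longrightarrow\bigoplus_{\eta\in S}\HH(\eta)^m
\]
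is a bounded surjection of Banach spaces. By the open mapping theorem, there is $c>0$ such that every element $e$ of the target has a preimage of norm at most $c\|e\|$.

\begin{prop}\label{prop:patch}
Let $X$ be defined over $K$. Suppose $C^\an$ is covered by connected open sets $W$, each equipped with a chart over $\M(W)$. Suppose any two of these charts are adjacent over $\HH(\eta)$ at every point $\eta$ of type $3$ in their overlap. Then $X(K)\neq\emptyset$.
\end{prop}

\begin{proof}
Pass to a nice refinement $(U_i)$, with charts $\varphi_i:\mathbb A^{N_i}\dashrightarrow X^\circ$ over $\M(U_i)$. For $\eta\in U_i\cap U_j$ with $i<j$, choose $\HH(\eta)$-points $a_{i\eta}$ and $a_{j\eta}$ at which the charts are smooth and have a common value $x_\eta$. Choose \'etale coordinates $u_\eta$ at $x_\eta$. They are injective on a neighborhood of $x_\eta$ in $X^\circ(\HH(\eta))$. The differential $L_{i\eta}$ of $u_\eta\varphi_i$ at $a_{i\eta}$ is surjective.

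By weak approximation, $K$ is dense in $\prod_{\eta\in S}\HH(\eta)$. Choose $N_i\times m$ matrices $B_i$ over $K$ such that $L_{i\eta}B_i$ is close to the identity for all $\eta\in S\cap U_i$. Choose $a_i\in K^{N_i}$ close to all the $a_{i\eta}$. For small $w=(w_i)$ in the source of $\delta$, put
\[
\Psi(w)_\eta=u_\eta\varphi_i(a_i+B_iw_i)-u_\eta\varphi_j(a_j+B_jw_j).
\]
The maps $u_\eta\varphi_i$ are given by convergent power series near $a_{i\eta}$. The Lipschitz constants of their non-linear parts tend to $0$ with the radius. So we can choose first the $B_i$, then a radius $R>0$, and finally the $a_i$, such that
\[
\|\Psi(w)-\Psi(w')-\delta(w-w')\|\leq\frac{\|w-w'\|}{2c}\quad\text{for }\|w\|,\|w'\|\leq R,
\]
and $\|\Psi(0)\|\leq R/c$.

Start from $w^{(0)}=0$. Given $w^{(l)}$, choose $e$ with $\delta e=-\Psi(w^{(l)})$ and $\|e\|\leq c\|\Psi(w^{(l)})\|$, and put $w^{(l+1)}=w^{(l)}+e$. The sequence stays in the ball of radius $R$, and $\|\Psi(w^{(l+1)})\|\leq\|\Psi(w^{(l)})\|/2$. It therefore converges to a zero $w$ of $\Psi$.

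The points $x_i=\varphi_i(a_i+B_iw_i)\in X^\circ(\M(U_i))$ are defined, since they are defined over $\HH(\eta)$ for $\eta\in S\cap U_i$. They agree at every $\eta\in S$. The ratios of their homogeneous coordinates glue to meromorphic functions on the connected curve $C^\an$. These lie in $K$ and define a point of $X(K)$.
\end{proof}

\subsection{Rational points}\label{ss:final}
We keep the notation $F$, $k$, $C$ and $K$ of Section \ref{ss:patch}.

\begin{thm}\label{thm:lgp}
Let $X$ be any cubic hypersurface over $K$ with a $0$-cycle of degree $1$. Suppose that, for every $\xi\in C^\an$, it has a point over the completion of $\M_\xi$. Then $X(K)\neq\emptyset$.
\end{thm}

These completions are rank one completions of $K$, so Theorem \ref{intro:lgp} follows.

\begin{proof}
Suppose $X(K)=\emptyset$. Then Lemma \ref{lem:shape} and Theorem \ref{thm:canonical} apply. The smooth variety $X^\circ$ has a point over the completion of the henselian field $\M_\xi$, hence over $\M_\xi$.

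By Lemma \ref{lem:charts}, there is a chart of class $\kappa_{\M_\xi}$. It is defined over $\M(W_\xi)$ for a connected open neighborhood $W_\xi$. After shrinking $W_\xi$, its class is $\kappa_{\M(W_\xi)}$. Take a nice refinement $(U_i)$ of the cover $(W_\xi)$. Each $U_i$ inherits a chart $\varphi_i$, defined on a neighborhood of $U_i$.

Let $\eta\in U_i\cap U_j$ with $i\neq j$. By functoriality, $\varphi_i$ and $\varphi_j$ both have class $\kappa_{\M_\eta}$ over $\M_\eta$. Lemma \ref{lem:charts} gives a chart $\Phi_\eta$ adjacent to both. This chart, and the points witnessing adjacency, are defined on a connected open neighborhood $W'_\eta$. Take the $W'_\eta$ pairwise disjoint, with $W'_\eta$ meeting only $U_i$ and $U_j$.

Now cover $C^\an$ by the $W'_\eta$, with the charts $\Phi_\eta$, and by the connected components of the disjoint open sets $U_i\setminus S$, with the charts $\varphi_i$. Proposition \ref{prop:patch} gives a $K$-point, a contradiction.
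\end{proof}

\begin{thm}\label{thm:goingup}
Let $F$ be a henselian discretely valued field of characteristic $0$, with residue field $k$. Suppose every extension of $k$ of transcendence degree at most $1$ satisfies \textup{(CS)}.
\begin{itemize}
\item[i)] Every extension of $F$ of transcendence degree at most $1$ satisfies \textup{(CS)}.
\item[ii)] If $F$ is complete, then $\Frac\OO_F[[u]]$ satisfies \textup{(CS)}.
\end{itemize}
\end{thm}

\begin{proof}
i) Property (CS) passes to filtered unions. It holds for finite extensions of $F$ by Proposition \ref{prop:hensel}. After replacing $F$ by a finite extension, it remains to treat $F(C)$ with $C$ geometrically connected.

Zeros of $f$ with bounded poles on $C$ form an $F$-scheme of finite type. By Greenberg's theorem \cite{Gre}, such a scheme has an $F$-point if it has a point over the completion. So we may assume that $F$ is complete. By (B1) and Proposition \ref{prop:hensel}, applied twice at rigid points, every $\M_\xi$ satisfies (CS). A cubic with a $0$-cycle of degree $1$ therefore has a point over every $\M_\xi$, and Theorem \ref{thm:lgp} applies.

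ii) Let $X$ be a counterexample over $K_0=\Frac\OO_F[[u]]$. This is the fraction field of the ring of bounded analytic functions on the open unit disc $\Delta\subset\PP^{1,\an}$. So $K_0\subset\M_\xi$ for all $\xi\in\Delta$.

Let $\mathcal B$ be the union, over $r<1$, of the rings of bounded analytic functions on $\{r<|u|<1\}$. This bounded Robba ring is a henselian discretely valued field with residue field $k((u))$; see \cite[\S15.1]{Ked}. It contains $K_0$, and it satisfies (CS) by Proposition \ref{prop:hensel}.

As in the proof of Theorem \ref{thm:lgp}, we obtain charts of class $\kappa$ near all points of $\Delta$. We also obtain a chart $\varphi_\infty$ of class $\kappa$ over the fraction field of the bounded functions on some annulus $\{r<|u|<1\}$. Attach $\varphi_\infty$ to the open set $\{|u|>r\}\subset\PP^{1,\an}$.

Now run the proofs of Theorem \ref{thm:lgp} and Proposition \ref{prop:patch} on $\PP^{1,\an}$, with one change. In each nice cover, merge the members that meet $\{|u|\geq1\}$ into a single connected affinoid $U_\infty$, carrying $\varphi_\infty$. Then $S\subset\Delta$. Both proofs compare and evaluate charts only at points of $S$, so they apply.

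The result is a point of $X$ whose coordinate ratios are meromorphic on $\Delta$. Their germs at the boundary lie in $\mathcal B$, because $\mathcal B$ contains $\M(U_\infty)$ and the coefficients of $\varphi_\infty$. Each ratio thus has finitely many poles. After multiplication by a polynomial in $u$, it is a bounded analytic function on $\Delta$. So the point is defined over $K_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro:main}]
Part A) is Theorem \ref{thm:global}. Together with (CS) for finite fields, it shows that finite fields of characteristic $p\geq5$ satisfy the hypothesis on $k$ in Theorem \ref{thm:goingup}. This gives B).

Algebraically closed fields satisfy that hypothesis by Tsen's theorem and Theorem \ref{thm:AS}. Part C) follows from Theorem \ref{thm:goingup}, by induction on $m$ in the case of iterated Laurent series.
\end{proof}

\end{document}
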